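\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\parenv{\lparen}{\rparen}
\DeclarePairedDelimiter\set{\{}{\}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eqdef}{\triangleq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\FB}{FB}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\begin{frontmatter}
\title{On Pairings with Prescribed Differences and Functional Batch Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

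\begin{abstract}
A functional batch code stores linear combinations of information bits so that any $k$ requested combinations can be recovered from disjoint sets of stored symbols. Zhang, Etzion and Yaakobi conjectured that the binary simplex code of dimension $s$ serves any $2^{s-1}$ requests. Behind this lies an older conjecture of Balister, Gy\H{o}ri and Schelp: any $2^{s-1}$ non-zero vectors of $\F_2^s$ with sum zero are the differences of some partition of $\F_2^s$ into pairs.

We prove both conjectures in every dimension. The proof repeatedly halves the multiset of differences, and uses the outcome to build a signed count of the partitions that is non-zero modulo a power of $2$. We also show that for every fixed $k$, the shortest functional $k$-batch code of dimension $s$ has length $ks/\log_2(k+1)+O(\log s)$.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $\F_2^s$ be the space of binary vectors of length $s$, with the standard bilinear form $u\cdot v$, and write $[n]\eqdef\set{1,\dots,n}$. Suppose $v_1,\dots,v_k\in\F_2^s$ are non-zero and not necessarily distinct. A \emph{pairing} with differences $v_1,\dots,v_k$ is a sequence of pairwise disjoint sets
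\[
\set{a_1,a_1+v_1},\ \dots,\ \set{a_k,a_k+v_k}\subseteq\F_2^s.
\]
Clearly $k\leq 2^{s-1}$, with equality exactly when the pairs partition the space. For $s\geq 2$ the elements of $\F_2^s$ add up to zero, so a pairing with $k=2^{s-1}$ can exist only if
\begin{equation}
\label{eq:zerosum}
v_1+v_2+\dots+v_{2^{s-1}}=0.
\end{equation}
In their work on set-sequential labelings of graphs, Balister, Gy\H{o}ri and Schelp~\cite{BalGyoSch11} conjectured that~\eqref{eq:zerosum} is also sufficient. We call this the \emph{pairing conjecture}.

A closely related question comes from coding theory. A \emph{functional $k$-batch code} of length $n$ and dimension $s$ is a sequence $g_1,\dots,g_n\in\F_2^s$ with the following property. For all non-zero requests $v_1,\dots,v_k\in\F_2^s$ there are pairwise disjoint recovery sets $R_1,\dots,R_k\subseteq[n]$ such that
\[
\sum_{j\in R_i}g_j=v_i \qquad\text{for all } i\in[k].
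\]
The least possible length is denoted by $\FB(s,k)$. These codes were introduced by Zhang, Etzion and Yaakobi~\cite{ZhaEtzYaa20}. They conjectured that the simplex code, which lists each non-zero vector once, is a functional $2^{s-1}$-batch code, and hence that
\begin{equation}
\label{eq:fbconj}
\FB(s,2^{s-1})=2^s-1.
\end{equation}
This is known as the \emph{functional batch code conjecture}. At the other extreme, where $k$ is fixed and $s$ grows, they showed that $\FB(s,k)/s$ is asymptotically at least $k/\log_2(k+1)$, and gave upper bounds with a larger constant.

Many special cases of the two conjectures are known. When all the $v_i$ lie outside some hyperplane, the pairing conjecture follows from a theorem of Hall~\cite{Hal52}. In~\cite{BalGyoSch11} it was verified for $s\leq 5$, and when half of the differences are equal and the others come in equal pairs. Further cases appear in~\cite{GolKim20}. Kov\'acs~\cite{Kov23} proved it when there are at most $s-2\log_2 s-1$ distinct differences, and, for large $s$, when a fraction $\frac12+\varepsilon$ of them coincide. The analogous problem over a field of odd prime order was solved in~\cite{PreMis09}.

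On the coding side, the simplex code is known to serve $2^{s-1}$ requests if they are unit vectors~\cite{WanKiaCasBru17}, or more generally if they have odd weight~\cite{HolKhaRieSka23}. For arbitrary requests, $\floor{\frac56 2^{s-1}}-s$ can be served by~\cite{YohYaa22}, and the rainbow-matching results of~\cite{MunPokSud23} give $(1-o(1))2^{s-1}$. Algebraic conditions that would imply~\eqref{eq:fbconj} were studied in~\cite{HolKhaRieSka23,YohEss25}. To our knowledge, both conjectures have remained open.

We prove the pairing conjecture for all $s\geq 2$, and thereby determine exactly which sequences, of any length, are the differences of a pairing. We deduce~\eqref{eq:fbconj} for all $s$, with recovery sets of size at most two. We also show that the lower bound of~\cite{ZhaEtzYaa20} for fixed $k$ is tight up to an additive $O(\log s)$. The proofs establish existence, and do not provide an efficient way of finding the recovery sets.

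Our proof shares a halving step with the argument by which Yu and Schwartz~\cite{YuSch26} bounded the second generalized packing radius of a code by its second generalized covering radius (all orders were later settled in~\cite{AlfMarNerTro26}). They take a multiset of projective points and divide each class of equal points in half. What is left over is the set $O$ of points of odd multiplicity, whose size has the same parity as that of the multiset. The halves are then tested against a projection whose kernel is a single point. We halve in a similar way, but repeatedly. The parity of $\abs{O}$ supplies a point outside $O$, and after projecting from that point we can halve again, until nothing is left over. The outcome tells us how to choose the signs in a Pfaffian that counts pairings.

The evaluation of this Pfaffian has no counterpart in~\cite{YuSch26}. It isolates a unique term of least $2$-adic valuation, a strategy that Thomas~\cite{Tho04} used for circulant determinants of prime-power order. In that setting the matrices involved commute. Ours need not, and the halving is what keeps the resulting signs under control.

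Section~\ref{sec:prelim} collects the standard tools. Section~\ref{sec:halving} contains the halving lemmas, and Section~\ref{sec:pairing} proves the pairing conjecture. The simplex code is treated in Section~\ref{sec:batch}, and the case of fixed $k$ in Section~\ref{sec:asymptotic}.

\section{Preliminaries}
\label{sec:prelim}

We write $\nu(x)$ for the $2$-adic valuation of $x\in\Q$, with $\nu(0)=\infty$, and $\beta(n)$ for the number of ones in the binary expansion of an integer $n\geq 0$. Legendre's formula states that
\begin{equation}
\label{eq:legendre}
\nu(n!)=n-\beta(n).
\end{equation}

For $v,u\in\F_2^s$, let $P(v,u)$ be the integer matrix, with rows and columns indexed by $\F_2^s$, that acts on the standard basis by
\[
P(v,u)e_a\eqdef(-1)^{u\cdot a}e_{a+v}.
\]
These are the real Pauli matrices. The $(a,a')$ entry of $P(v,u)$ is $\pm1$ if $a+a'=v$, and is $0$ otherwise. Directly from the definition,
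\begin{align}
P(v,u)P(v',u')&=(-1)^{u\cdot v'}P(v+v',u+u'), \label{eq:product}\\
P(v,u)P(v',u')&=(-1)^{u\cdot v'+u'\cdot v}P(v',u')P(v,u), \label{eq:commute}\\
P(v,u)^{\mathsf T}&=(-1)^{u\cdot v}P(v,u), \label{eq:transpose}\\
\tr P(v,u)&=\begin{cases}2^s, & v=u=0,\\ 0, & \text{otherwise.}\end{cases} \label{eq:trace}
\end{align}

The Pfaffian of a skew-symmetric $2m\times 2m$ matrix $A$ is a sum over all partitions of the index set into $m$ pairs. Each partition contributes, with a sign, the product of the $m$ entries $A_{a,a'}$ indexed by its pairs. The Pfaffian satisfies $\Pf(A)^2=\det A$. We need its standard expansion in traces, and include the short derivation.

\begin{lemma}
\label{lem:expansion}
Let $J,A_1,\dots,A_m$ be skew-symmetric $2m\times2m$ matrices over $\Q$, with $J$ invertible, and let $Q_i\eqdef J^{-1}A_i$. For $B\subseteq[m]$ of size $b\geq1$, define
\[
w(B)\eqdef\frac{(-1)^{b-1}}{2b}\sum_{(i_1,\dots,i_b)}\tr(Q_{i_1}\cdots Q_{i_b}),
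\]
where the sum is over the $b!$ orderings of $B$. Then the coefficient of $y_1\cdots y_m$ in $\Pf(J+\sum_i y_iA_i)$ is
\[
\Pf(J)\sum_{\cP}\prod_{B\in\cP}w(B),
\]
where $\cP$ ranges over the partitions of $[m]$ into non-empty blocks.
\end{lemma}

\begin{proof}
We work in the ring $\Q[y_1,\dots,y_m]/(y_1^2,\dots,y_m^2)$. Put $Y\eqdef\sum_i y_iQ_i$ and $y_B\eqdef\prod_{i\in B}y_i$. The formal identity $\det(I+Y)=\exp\tr\log(I+Y)$ gives
\[
\parenv*{\frac{\Pf(J+\sum_i y_iA_i)}{\Pf(J)}}^2
=\exp\parenv*{\sum_{b\geq1}\frac{(-1)^{b-1}}{b}\tr Y^b}
=\exp\parenv*{2\sum_{B\neq\emptyset}w(B)y_B}.
\]
Two elements with constant term $1$ and equal squares are equal, because their sum is a unit. Therefore
\[
\frac{\Pf(J+\sum_i y_iA_i)}{\Pf(J)}=\exp\parenv*{\sum_{B\neq\emptyset}w(B)y_B}=\prod_{B\neq\emptyset}\parenv*{1+w(B)y_B}.
\]
Comparing the coefficients of $y_1\cdots y_m$ finishes the proof.
\end{proof}

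The following estimate is used only in Section~\ref{sec:asymptotic}.

\begin{lemma}[{\cite[Theorem 11.1.3]{CovTho06}}]
\label{lem:types}
Consider a word of length $n$ over an alphabet of size at most $q$, whose letter frequencies have entropy $\eta$ bits. The word has at least $(n+1)^{-q}2^{n\eta}$ distinct rearrangements.
\end{lemma}

\section{Repeated Halving}
\label{sec:halving}

This section contains the combinatorial part of the proof. Lemma~\ref{lem:halve} arranges an even number of non-zero vectors in couples, so that the two members of a couple cannot be told apart by the functionals attached to later couples. Lemmas~\ref{lem:divisible} and~\ref{lem:twins} then evaluate, $2$-adically, a signed count of orderings for graphs with the corresponding property.

We begin with an iterated halving, each round of which resembles the bisection in~\cite[Lemma 3]{YuSch26}. Over $\F_2$, projective points are simply non-zero vectors.

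\begin{lemma}
\label{lem:halve}
Let $W\neq\set{0}$ be a finite-dimensional vector space over $\F_2$, and let $v_1,\dots,v_{2h}\in W$ be non-zero, $h\geq0$. After reordering the vectors, there are linear functionals $u_1,\dots,u_{h+1}$ on $W$, with $u_{h+1}\neq0$, such that
\begin{align}
u_j(v_{2j-1})=u_j(v_{2j})&=1 &&\text{for all } j\in[h], \label{eq:one}\\
u_l(v_{2j-1}+v_{2j})&=0 &&\text{for all } j\in[h] \text{ and } j\leq l\leq h+1. \label{eq:later}
\end{align}
\end{lemma}

\begin{proof}
We use induction on $\dim W$. If $\dim W=1$, all the vectors are equal, and we take every $u_l$ to be the non-zero functional.

Let $\dim W\geq2$, and let $O$ be the set of vectors that occur an odd number of times in the list. Set aside one copy of each element of $O$. The rest of the list splits into couples of equal vectors, and we place these couples first. For each of them choose any functional satisfying~\eqref{eq:one}. Since $v_{2j-1}+v_{2j}=0$ for these couples, \eqref{eq:later} holds for them however the other functionals are chosen.

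It remains to order $O$. The list has even length, so $\abs{O}$ is even, whereas the number of non-zero vectors in $W$ is odd. Hence there is a non-zero $c\in W\setminus O$. The images of the elements of $O$ in $W/\set{0,c}$ form a list of an even number of non-zero vectors, possibly with repetitions. Apply the induction hypothesis to this list, order $O$ accordingly, and compose the resulting functionals with the quotient map. The last functional stays non-zero. Conditions~\eqref{eq:one} and~\eqref{eq:later} for a couple inside $O$ involve only these functionals, so they are inherited from the quotient.
\end{proof}

Next, let $\Gamma$ be a simple graph whose vertices are $n\geq1$ distinct integers. For an ordering $\pi$ of the vertices, let $\inv_\Gamma(\pi)$ be the number of edges whose larger endpoint comes first in $\pi$, and define
\[
f(\Gamma)\eqdef\sum_{\pi}(-1)^{\inv_\Gamma(\pi)}.
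\]

To study this sum we group the orderings. Write $n=2^{t_1}+\dots+2^{t_r}$ with $t_1>\dots>t_r\geq0$. A \emph{halving scheme} consists of a partition of the vertex set into parts of sizes $2^{t_1},\dots,2^{t_r}$, together with a division of each part into two halves of equal size, of each half into two halves, and so on down to single vertices. Each division is an unordered pair $\set{L,R}$, called a \emph{split}. By~\eqref{eq:legendre}, a scheme has $n-r=\nu(n!)$ splits. Let $e(L,R)$ be the number of edges between $L$ and $R$. A scheme is \emph{even} if $e(L,R)$ is even for each of its splits, and $N(\Gamma)$ denotes the number of even schemes.

\begin{lemma}
\label{lem:divisible}
For every graph $\Gamma$ on $n$ vertices, $\nu(f(\Gamma))\geq\nu(n!)$. Equality holds if and only if $N(\Gamma)$ is odd.
\end{lemma}

\begin{proof}
An ordering determines a scheme: cut it into consecutive segments of lengths $2^{t_1},\dots,2^{t_r}$, and keep cutting each segment in the middle. The orderings that determine a given scheme correspond bijectively to the ways of choosing, at every split, which half comes first.

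Changing the choice at one split $\set{L,R}$ reverses the relative order of each pair in $L\times R$, and of no other pair. It therefore multiplies $(-1)^{\inv_\Gamma(\pi)}$ by $(-1)^{e(L,R)}$. Thus the total contribution of a scheme to $f(\Gamma)$ is
\[
\pm\prod_{\set{L,R}}\parenv*{1+(-1)^{e(L,R)}},
\]
where the product is over its splits. This equals $\pm2^{\nu(n!)}$ if the scheme is even, and $0$ otherwise. Hence $f(\Gamma)/2^{\nu(n!)}$ is an integer with the same parity as $N(\Gamma)$.
\end{proof}

The last lemma of the section gives a family of graphs for which equality holds.

\begin{lemma}
\label{lem:twins}
Let $\Gamma$ be a graph on $[2h]$, $h\geq1$. Suppose that for every $j\in[h]$ the vertices $2j-1$ and $2j$ are non-adjacent, and have the same neighbors in $\set{2j+1,\dots,2h}$. Then
\[
\nu(f(\Gamma))=\nu((2h)!).
\]
\end{lemma}

\begin{proof}
For $0\leq j\leq h$, let $\Gamma_j$ be the graph on $[2h]$ obtained from $\Gamma$ by deleting all edges that meet $[2j]$. Then $\Gamma_0=\Gamma$. The graph $\Gamma_h$ has no edges, so $f(\Gamma_h)=(2h)!$, and $N(\Gamma_h)$ is odd by Lemma~\ref{lem:divisible}. By the same lemma, it suffices to prove that
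\begin{equation}
\label{eq:step}
N(\Gamma_{j-1})\equiv N(\Gamma_j)\pmod 2 \qquad\text{for all } j\in[h].
\end{equation}

Let $\tau$ be the transposition of $2j-1$ and $2j$. It is an automorphism of both $\Gamma_{j-1}$ and $\Gamma_j$, so it acts as an involution on the even schemes of each. Modulo $2$, we may therefore count only the even schemes fixed by $\tau$.

The number of vertices is even, so in any scheme each vertex lies in exactly one set of size two. Suppose this set is $\set{2j-1,x}$ with $x\neq 2j$. The image of the scheme under $\tau$ then contains $\set{2j,x}$, and is a different scheme. Thus every scheme fixed by $\tau$ contains the set $\set{2j-1,2j}$.

Consider such a scheme. The split of $\set{2j-1,2j}$ is crossed by no edge in either graph. Every other split either involves neither of the two vertices, or has both on the same side. They have the same neighbors in $\Gamma_{j-1}$, so an even number of the edges incident with them cross that split. Deleting these edges changes the parity of no $e(L,R)$. Hence the scheme is even for $\Gamma_{j-1}$ if and only if it is even for $\Gamma_j$, which proves~\eqref{eq:step}.
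\end{proof}

\section{Pairings with Prescribed Differences}
\label{sec:pairing}

We now combine these lemmas to prove the pairing conjecture. The functionals of Lemma~\ref{lem:halve} turn each difference into a skew-symmetric matrix, and a coefficient of the resulting Pfaffian counts the pairings with signs. When this coefficient is expanded by Lemma~\ref{lem:expansion}, the partition with a single block has smaller valuation than all the others, so it cannot be cancelled.

\begin{theorem}
\label{th:pairing}
Let $s\geq2$ and $m=2^{s-1}$. If $v_1,\dots,v_m\in\F_2^s$ are non-zero and have sum zero, then there is a pairing with differences $v_1,\dots,v_m$. In fact, there are at least $2^{m-1}$ such pairings.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:halve} with $W=\F_2^s$ and $h=m/2$, and reorder the differences accordingly. Using the bilinear form, we regard $u_1,\dots,u_{h+1}$ as vectors of $\F_2^s$. Since $u_{h+1}\neq0$, there is a vector $v_0$ with $u_{h+1}\cdot v_0=1$. Define
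\[
J\eqdef P(v_0,u_{h+1}),\qquad A_i\eqdef P(v_i,u_{\ceil{i/2}})\quad\text{for } i\in[m].
\]
By~\eqref{eq:transpose} and~\eqref{eq:one}, these $2m\times2m$ matrices are skew-symmetric. As $J$ is a signed permutation matrix, $\Pf(J)=\pm1$.

Let $K$ be the coefficient of $y_1\cdots y_m$ in $\Pf(J+\sum_i y_iA_i)$. The $(a,a')$ entry of this matrix is a constant plus a sum of terms $\pm y_i$, one for each $i$ with $v_i=a+a'$. A contribution to $K$ thus comes from a partition of $\F_2^s$ into $m$ pairs, together with a numbering of the pairs in which the $i$-th pair has difference $v_i$. In other words, $K$ is a sum of terms $\pm1$, one for each pairing with differences $v_1,\dots,v_m$. Both claims will therefore follow from
\begin{equation}
\label{eq:goal}
\nu(K)=m-1.
\end{equation}

By~\eqref{eq:product},
\begin{equation}
\label{eq:Q}
Q_i\eqdef J^{-1}A_i=\pm P(v_i+v_0,\,u_{\ceil{i/2}}+u_{h+1}).
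\end{equation}
By~\eqref{eq:commute}, any two of these matrices either commute or anticommute. Let $\Gamma$ be the graph on $[m]$ in which $i$ and $i'$ are adjacent when $Q_i$ and $Q_{i'}$ anticommute.

We claim that $\Gamma$ satisfies the hypothesis of Lemma~\ref{lem:twins}. For $j\in[h]$ we have
\[
Q_{2j-1}Q_{2j}=\pm P(v_{2j-1}+v_{2j},\,0).
\]
If $i\geq 2j-1$, then~\eqref{eq:later} gives
\[
(u_{\ceil{i/2}}+u_{h+1})\cdot(v_{2j-1}+v_{2j})=0,
\]
so $Q_i$ commutes with $Q_{2j-1}Q_{2j}$. Taking $i=2j-1$ shows that $2j-1$ and $2j$ are non-adjacent. Taking $i>2j$ shows that $i$ is adjacent to both of them or to neither. This proves the claim, and hence
\begin{equation}
\label{eq:fGamma}
\nu(f(\Gamma))=\nu(m!)=m-1.
\end{equation}

We turn to the weights $w(B)$ of Lemma~\ref{lem:expansion}. For $B\subseteq[m]$ of size $b\geq1$, let $\Gamma[B]$ be the induced subgraph, and let $Q_B$ be the product of the $Q_i$, $i\in B$, in increasing order. The product taken in another order $\pi$ equals $(-1)^{\inv_{\Gamma[B]}(\pi)}Q_B$, as one sees by sorting it with adjacent transpositions. Therefore
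\begin{equation}
\label{eq:w}
w(B)=\frac{(-1)^{b-1}}{2b}\,f(\Gamma[B])\tr Q_B.
\end{equation}
By~\eqref{eq:product} and~\eqref{eq:trace}, $\tr Q_B\in\set{0,2m,-2m}$. There are two kinds of blocks.

\textbf{Case 1:} $B=[m]$. When we multiply the matrices~\eqref{eq:Q}, the vectors $v_0$ and $u_{h+1}$ occur $m$ times, which is even. Each of $u_1,\dots,u_h$ occurs twice, and $v_1+\dots+v_m=0$. Thus $Q_{[m]}=\pm I$, and $w([m])=\pm f(\Gamma)$. By~\eqref{eq:fGamma},
\[
\nu(w([m]))=m-1.
\]

\textbf{Case 2:} $b<m$. Here $0\leq b-1\leq 2^{s-1}-2$, so $\beta(b-1)\leq s-2$. Then
\begin{align*}
\nu(w(B))&\overset{(a)}{\geq}\nu(m)+\nu(b!)-\nu(b)=(s-1)+\nu((b-1)!)\\
&\overset{(b)}{=}(s-1)+(b-1)-\beta(b-1)\geq b,
\end{align*}
where $(a)$ uses~\eqref{eq:w} and Lemma~\ref{lem:divisible}, and $(b)$ uses~\eqref{eq:legendre}.

By Lemma~\ref{lem:expansion}, $K=\pm\sum_{\cP}\prod_{B\in\cP}w(B)$. The partition with one block contributes a term of valuation $m-1$. In any other partition all the blocks fall under Case 2, so its term has valuation at least $\sum_{B\in\cP}\abs{B}=m$. This proves~\eqref{eq:goal}.
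\end{proof}

The theorem also decides the question for shorter sequences.

\begin{corollary}
\label{cor:partial}
Let $s\geq2$ and $k\leq m=2^{s-1}$, and let $v_1,\dots,v_k\in\F_2^s$ be non-zero, with sum $\sigma$. A pairing with these differences exists if and only if one of the following holds:
\begin{itemize}
\item $k\leq m-2$,
\item $k=m-1$ and $\sigma\neq0$,
\item $k=m$ and $\sigma=0$.
\end{itemize}
\end{corollary}

\begin{proof}
The points not covered by a pairing add up to $\sigma$. There are none if $k=m$, and two distinct ones if $k=m-1$. This gives necessity.

For sufficiency, by Theorem~\ref{th:pairing} it is enough to extend the list to $m$ non-zero vectors with sum zero. If $k=m-1$, append $\sigma$. If $k\leq m-2$, first append arbitrary non-zero vectors until there are $m-2$, with sum $\sigma'$. Then append $z$ and $z+\sigma'$ for some $z\notin\set{0,\sigma'}$.
\end{proof}

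\section{The Simplex Code}
\label{sec:batch}

Requests to a batch code need not satisfy~\eqref{eq:zerosum}. This causes no difficulty, because a pairing can be translated, and so one request can be served by a single symbol. The connection between pairings and the simplex code is known (see~\cite{YohYaa22,HolKhaRieSka23}), and we give the details for completeness.

\begin{theorem}
\label{th:simplex}
For every $s\geq1$, the simplex code of dimension $s$ is a functional $2^{s-1}$-batch code, with recovery sets of size at most two.
\end{theorem}

\begin{proof}
The case $s=1$ is trivial, so let $s\geq2$ and $m=2^{s-1}$. Let $v_1,\dots,v_m$ be non-zero requests with sum $\sigma$. They cannot all equal $\sigma$, since that would give $v_1=\sigma=m\sigma=0$. We may therefore assume that $v_m\neq\sigma$, that is, $v_1+\dots+v_{m-1}\neq0$.

By Corollary~\ref{cor:partial}, there is a pairing with differences $v_1,\dots,v_{m-1}$. Let $a$ be a point that it does not cover. Translating all the pairs by $a+v_m$ gives a pairing with the same differences that does not cover $v_m$. We serve the last request by the stored vector $v_m$. For $i<m$, we serve the $i$-th request by the non-zero vectors of the $i$-th pair.
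\end{proof}

Together with the usual averaging bound, this gives the optimal length whenever the number of requests is a multiple of $2^{s-1}$. The case $\lambda=1$ is~\eqref{eq:fbconj}.

\begin{corollary}
For all integers $s,\lambda\geq1$,
\[
\FB(s,\lambda2^{s-1})=\lambda(2^s-1).
\]
\end{corollary}

\begin{proof}
For the upper bound, take $\lambda$ copies of the simplex code and apply Theorem~\ref{th:simplex} to each.

Conversely, let $g_1,\dots,g_n$ be a functional $k$-batch code. Given $u\neq0$, request $k$ copies of a vector $v$ with $u\cdot v=1$. Each recovery set contains an index $j$ with $u\cdot g_j=1$, so there are at least $k$ such indices. A fixed $g_j$ satisfies $u\cdot g_j=1$ for at most $2^{s-1}$ vectors $u$. Summing over $u\neq0$ gives $2^{s-1}n\geq(2^s-1)k$.
\end{proof}

\section{Asymptotics for a Fixed Number of Requests}
\label{sec:asymptotic}

Finally, we fix $k$ and let the dimension grow. Serving $k$ requests is then a covering problem for $k\times n$ matrices, similar to the one that defines the generalized covering radius, and the lower bound of~\cite{ZhaEtzYaa20} plays the role of the ball-covering bound used in~\cite{YuSch26}. We show that this bound is tight. We first cover half of all request lists by a second-moment argument, and then cover the rest by the density-squaring method of Cohen and Frankl~\cite{CohFra85}. That method was recently applied to generalized covering codes in~\cite{LiShaWei26}.

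Let $E\subseteq\F_2^k$ consist of the zero vector and the $k$ unit vectors, and put
\[
\rho\eqdef\frac{\log_2(k+1)}{k}.
\]
We write the stored vectors as the rows of $G\in\F_2^{n\times s}$, and the requests as the rows of $V\in\F_2^{k\times s}$. Zero requests may be allowed, since the empty set serves them. Then $G$ serves $V$ if and only if $XG=V$ for some $X\in\F_2^{k\times n}$ whose columns all lie in $E$. When $k+1$ divides $n$, let $\cT$ be the set of such matrices $X$ in which each element of $E$ occurs as a column exactly $n/(k+1)$ times.

\begin{lemma}
\label{lem:collision}
Let $U\subseteq\F_2^k$ be a subspace of row vectors, of dimension $t$. If $X$ and $X'$ are independent and uniform in $\cT$, then
\[
\Pr\parenv*{uX=uX' \text{ for all } u\in U}\leq(n+1)^{k+1}2^{-t\rho n}.
\]
\end{lemma}

\begin{proof}
Let the rows of $M\in\F_2^{t\times k}$ be a basis of $U$. The image of $E$ under $x\mapsto Mx$ contains $0$ and spans $\F_2^t$, so it has at least $t+1$ elements. Hence the sizes $d_1,d_2,\dots$ of the non-empty fibers in $E$ satisfy $\sum_i(d_i-1)\leq k-t$. By convexity, $d\log_2d\leq(d-1)(k+1)\rho$ for $1\leq d\leq k+1$. The column frequencies of $MX$ therefore have entropy
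\[
\log_2(k+1)-\frac{1}{k+1}\sum_i d_i\log_2d_i\geq k\rho-(k-t)\rho=t\rho.
\]
Given $X$, the matrix $MX'$ is uniform among the distinct column rearrangements of $MX$. The bound now follows from Lemma~\ref{lem:types}.
\end{proof}

\begin{theorem}
For every fixed $k\geq1$, as $s\to\infty$,
\[
\FB(s,k)=\frac{ks}{\log_2(k+1)}+O(\log s).
\]
\end{theorem}

\begin{proof}
A code of length $n$ serves at most $(k+1)^n$ of the $2^{ks}$ matrices $V$, so $\FB(s,k)\geq s/\rho$.

For the upper bound, let $n$ be the least positive multiple of $k+1$ such that
\[
\rho n\geq s+k+1+(k+1)\log_2(n+1).
\]
Then $n=s/\rho+O(\log s)$, and for $t\geq1$ the probability in Lemma~\ref{lem:collision} is at most $2^{-t(s+k+1)}$. Choose $G\in\F_2^{n\times s}$ and $X,X'\in\cT$ independently and uniformly. Conditioned on $X$ and $X'$, the event $XG=X'G$ has probability $2^{-s(k-t)}$, where $t$ is the dimension of the left kernel of $X-X'$. There are at most $2^{kt}$ subspaces of dimension $t$ in $\F_2^k$, so
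\[
\Pr(XG=X'G)\leq2^{-ks}\parenv*{1+\sum_{t=1}^k2^{kt}\,2^{st}\,2^{-t(s+k+1)}}\leq2\cdot2^{-ks}.
\]
Fix a matrix $G$ for which this bound holds over the choice of $X$ and $X'$. By the Cauchy--Schwarz inequality, the set $S\eqdef\set{XG:X\in\cT}$ contains at least half of $\F_2^{k\times s}$.

If a set misses a fraction $\varepsilon$ of $\F_2^{k\times s}$, then its union with a uniformly random translate of itself misses a fraction $\varepsilon^2$ on average. Let $\ell$ be the least integer with $2^\ell>ks$. Applying this observation $\ell$ times, we find $Z_1,\dots,Z_\ell\in\F_2^{k\times s}$ such that $S+\operatorname{span}(Z_1,\dots,Z_\ell)$ misses a fraction at most $2^{-2^\ell}<2^{-ks}$. It therefore misses nothing, and every $V$ can be written as
\[
V=XG+\sum_{j\in D}Z_j,\qquad X\in\cT,\quad D\subseteq[\ell].
\]
Append the $k\ell$ rows of $Z_1,\dots,Z_\ell$ to $G$ as additional stored vectors. The $i$-th request is served by the rows of $G$ selected by the $i$-th row of $X$, together with the $i$-th rows of the matrices $Z_j$, $j\in D$. These recovery sets are pairwise disjoint. Thus $\FB(s,k)\leq n+k\ell=s/\rho+O(\log s)$.
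\end{proof}

\begin{thebibliography}{99}

\bibitem{BalGyoSch11}
P.~N. Balister, E.~Gy\H{o}ri, R.~H. Schelp, Coloring vertices and edges of a graph by nonempty subsets of a set, European J. Combin. 32 (2011) 533--537.

\bibitem{ZhaEtzYaa20}
Y.~Zhang, T.~Etzion, E.~Yaakobi, Bounds on the length of functional PIR and batch codes, IEEE Trans. Inform. Theory 66 (2020) 4917--4934.

\bibitem{Hal52}
M.~Hall, Jr., A combinatorial problem on abelian groups, Proc. Amer. Math. Soc. 3 (1952) 584--587.

\bibitem{GolKim20}
L.~Golowich, C.~Kim, New classes of set-sequential trees, Discrete Math. 343 (2020) 111741.

\bibitem{Kov23}
B.~Kov\'acs, Finding a perfect matching of $\F_2^n$ with prescribed differences, arXiv:2310.17433 (2023).

\bibitem{PreMis09}
E.~Preissmann, M.~Mischler, Seating couples around the King's table and a new characterization of prime numbers, Amer. Math. Monthly 116 (2009) 268--272.

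\bibitem{WanKiaCasBru17}
Z.~Wang, H.~M. Kiah, Y.~Cassuto, J.~Bruck, Switch codes: codes for fully parallel reconstruction, IEEE Trans. Inform. Theory 63 (2017) 2061--2075.

\bibitem{HolKhaRieSka23}
H.~D.~L. Hollmann, K.~Khathuria, A.-E. Riet, V.~Skachek, On some batch code properties of the simplex code, Des. Codes Cryptogr. 91 (2023) 1595--1605.

\bibitem{YohYaa22}
L.~Yohananov, E.~Yaakobi, Almost optimal construction of functional batch codes using extended simplex codes, IEEE Trans. Inform. Theory 68 (2022) 6434--6451.

\bibitem{MunPokSud23}
D.~Munh\'a Correia, A.~Pokrovskiy, B.~Sudakov, Short proofs of rainbow matching results, Int. Math. Res. Not. (2023).

\bibitem{YohEss25}
L.~Yohananov, I.~B. Essayag, Optimal functional $2^{s-1}$-batch codes: exploring new sufficient conditions, preprint (2025).

\bibitem{YuSch26}
W.~Yu, M.~Schwartz, On the generalized packing and covering radii of codes, arXiv:2609.14477 (2026).

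\bibitem{AlfMarNerTro26}
G.~N. Alfarano, G.~Marino, A.~Neri, R.~Trombetti, A proof of the generalized packing-covering conjecture, arXiv:2609.34910 (2026).

\bibitem{Tho04}
H.~Thomas, The number of terms in the permanent and the determinant of a generic circulant matrix, J. Algebraic Combin. 20 (2004) 55--60.

\bibitem{CovTho06}
T.~M. Cover, J.~A. Thomas, Elements of Information Theory, 2nd ed., Wiley, 2006.

\bibitem{CohFra85}
G.~Cohen, P.~Frankl, Good coverings of Hamming spaces with spheres, Discrete Math. 56 (1985) 125--131.

\bibitem{LiShaWei26}
H.~Li, C.~Shangguan, H.~Wei, The optimal asymptotic rate of generalized covering codes, arXiv:2608.24856 (2026).

\end{thebibliography}

\end{document}
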